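\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\gap}{gap}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\title{The Lifshitz law for 2D Ising with plus boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
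We consider Glauber dynamics for the 2D Ising model on an $n\times n$ box with plus boundary conditions, at any temperature below the critical one. The picture of a minus droplet contracting by curvature predicts a mixing time of order $n^2$. The best upper bound, obtained recently by Ganguly and Gheissari, was $n^{C_\beta}$ with an unspecified exponent. We prove that the mixing time is $\Theta(n^2)$ and that the spectral gap is $\Theta(1/n)$. We also prove that the spin autocorrelation in the infinite-volume plus phase is $\exp(-\Theta(\sqrt t))$, as conjectured by Huse and Fisher.

The main step is a Hardy inequality, which says that configurations containing a large minus cluster are left at rate $1/n$. It is a sum of local inequalities along the convex hull of the droplet, each proved by shuffling the renewal components of a single interface.
\end{abstract}

\tableofcontents

\section{Introduction}

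The Ising model on a finite set $U\subset\Z^2$, at inverse temperature $\beta$ and with boundary condition $\tau$, is the measure
\[
\pi_U^\tau(\sigma)\propto\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y\Big),\qquad \sigma\in\{-1,+1\}^U,
\]
where the sum is over the edges meeting $U$ and $\sigma=\tau$ off $U$. For $\beta>\beta_c=\frac12\log(1+\sqrt2)$ there are two pure phases, $\pi^+_{\Z^2}$ and $\pi^-_{\Z^2}$.

In the Glauber dynamics $(X_t)$, each spin of $U$ is resampled at rate one from its conditional law given the others. Writing $\pi=\pi_U^\tau$, and $\Var_x$ for the conditional variance in the spin at $x$, put
\[
\cE_A(g)=\sum_{x\in A}\pi[\Var_x(g)],\qquad \cE=\cE_U,\qquad \gap=\inf_g\frac{\cE(g)}{\Var_\pi(g)} .
\]
The mixing time $\tmix$ is the first time at which the law of $X_t$ is within total-variation distance $1/4$ of $\pi$ for every initial state.

On $\Lambda_n=[1,n]^2\cap\Z^2$ with plus boundary conditions and $\beta>\beta_c$, a system started from all minus has to expel a macroscopic droplet. Lifshitz~\cite{Lif} argued that the droplet's boundary moves with a speed proportional to its curvature, so that this takes time of order $n^2$. From the same picture, Huse and Fisher~\cite{HF} predicted that equilibrium autocorrelations decay like $e^{-c\sqrt t}$. The quadratic law is known at and near zero temperature~\cite{FSS,CMST,LST}, and up to logarithms for solid-on-solid interfaces~\cite{CMT}.

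At fixed temperature, the upper bound on $\tmix$ went from $\exp(n^{1/2+o(1)})$~\cite{Mar} to $\exp(n^{\epsilon})$~\cite{MT}, both for large $\beta$, and then to $n^{O(\log n)}$ for all $\beta>\beta_c$~\cite{LMST}. Ganguly and Gheissari~\cite{GG} recently proved the first polynomial bound, $\tmix\le n^{C_\beta}$. They deduced that autocorrelations decay at least as fast as $e^{-t^c}$ for some $c(\beta)>0$. In the other direction, Bodineau and Martinelli~\cite{BM} showed that, up to powers of $\log n$, the inverse gap is at least $n$ and the log-Sobolev constant is at least $n^2$.

We determine the order of the mixing time throughout the low-temperature regime.

\begin{theorem}\label{thm:mix}
Fix $\beta>\beta_c$. There are $c,C>0$ such that, for all $n$, the Glauber dynamics on $\Lambda_n$ with plus boundary conditions satisfies
\[
cn^2\le \tmix\le Cn^2 .
\]
\end{theorem}

The upper bound comes from a sharp estimate on the spectral gap.

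\begin{theorem}\label{thm:gap}
Fix $\beta>\beta_c$. There are $c,C>0$ such that the same dynamics has $c/n\le\gap\le C/n$. The lower bound holds for every nonempty $\Lambda\subset\Lambda_n$ with plus boundary conditions.
\end{theorem}

These results and their proofs also give the Huse--Fisher law.

\begin{corollary}\label{cor:auto}
Fix $\beta>\beta_c$. There are $c,C>0$ such that the dynamics on $\Z^2$ started from $\pi^+_{\Z^2}$ satisfies, for all $t\ge0$,
\[
ce^{-C\sqrt t}\le \Cov\big(X_0(0),X_t(0)\big)\le Ce^{-c\sqrt t}.
\]
\end{corollary}

We do not identify the constants. In particular, cutoff and convergence of the droplet to a curvature flow remain open.

\subsection{Challenges and ideas}

The argument of~\cite{GG} loses a power of $n$ in three places. It releases the sites of the box one at a time, waiting for equilibrium after each. It pays a constant factor at each of $\log n$ scales of the interface. Finally, it treats windows of width $C\log n$ by a bound that is exponential in the width.

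We avoid the first loss by working with the Dirichlet form, which is additive over disjoint regions and so lets all parts of the droplet relax at once. We avoid the second by permuting the renewal components of the interface, which reaches the diffusive time scale in one step. For the third, we show that a defect of size $k$ costs only $e^{o(k)}$ to handle. Defects have exponential tails, so their \emph{average} cost is bounded.

We do not use the mixing theorems of~\cite{GG}, but we take three things from that paper. One is its version, for tilted directions, of the renewal representation of Ioffe, Ott, Shlosman and Velenik~\cite{IOSV}. Another is the plan of decomposing the variance according to the interface and discarding rare configurations through a weak Poincar\'e inequality. The last is the two-block argument with revealed minus clusters, which appears in Lemma~\ref{lem:pure}. The sweep in Lemma~\ref{lem:slit} is due to Martinelli~\cite{Mar}. The use of windows in which curvature just beats fluctuations follows~\cite{CMT}. The linear drift of partial sums under transpositions is a mean-field relative of Wilson's observation~\cite{Wil}, and the passage to adjacent exchanges is the moving-particle argument of~\cite{Qua,DSC}. The lower bounds use entropy dissipation as in~\cite{GPV}, with a droplet observable in the spirit of~\cite{BM}.

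\section{Proof sketch}

\subsection{From a Hardy inequality to the mixing time}
Let $S$ be the union of the minus clusters of diameter at least $(\log n)^{3/2}$. We prove that, for every $g$,
\begin{equation}\label{eq:hardy}
\pi[g^2\one_{S\neq\emptyset}]\le Cn\,\cE(g)+n^{-10}\pi[g^2].
\end{equation}
On $\{S=\emptyset\}$ a Poincar\'e inequality holds with constant $n^{o(1)}$, so \eqref{eq:hardy} gives $\gap\ge c/n$. The chain started from all minus soon dominates $\pi^-_{\Lambda_n}$, whose density with respect to $\pi$ is only $e^{O(n)}$. Hence $\tmix\le Cn/\gap$.

\subsection{Adding up local rates}
Suppose that, in a window of width $\ell$, the set $S$ bulges by a large multiple of $H=\sqrt{\ell\log n}$. We show that this event obeys a Hardy inequality with rate $(\log n)/\ell^2$, involving only the spins of the window. A round droplet bulges in this way when $\ell^3\asymp n^2\log n$, and its $n/\ell$ windows then have total rate $1/n$. A dyadic argument shows that no shape has a smaller total.

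\subsection{Shuffling the interface}
By monotonicity, it suffices to show that a single interface with Dobrushin boundary conditions comes down from height $O(H)$ in time $O(\ell^2)$. Its renewal components are essentially exchangeable, and random transpositions pull it towards its chord. A transposition is a product of $O(\ell)$ exchanges of neighbouring components. Each exchange changes the spin configuration in a region of random size with exponential tails.

\subsection{Outline of paper}
Section~\ref{sec:prelim} collects the equilibrium inputs. Section~\ref{sec:local} treats relaxation on short scales, and Section~\ref{sec:interface} proves the local Hardy inequality. Section~\ref{sec:upper} deduces \eqref{eq:hardy} and the upper bounds on the relaxation and mixing times. Section~\ref{sec:lower} proves the matching lower bounds and Corollary~\ref{cor:auto}.

\section{Low-temperature representation and interfaces}\label{sec:prelim}

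From now on $\beta>\beta_c$ is fixed, constants may depend on $\beta$, and $n$ is large. A quantity is \emph{negligible} if it is $O(n^{-K})$ for every $K$. We set
\[
w=\lceil(\log n)^{3/2}\rceil,\qquad t_0=n^{1/10}.
\]
Diameters and the boxes $B_k(x)$ of radius $k$ refer to the supremum norm, and $|\cdot|$ is the Euclidean norm. Configurations are extended to $\Z^2$ by their boundary condition. A \emph{minus cluster} is a nearest-neighbour component of minus sites. Given a non-vertical line, $\hgt(x)$ is the signed vertical distance of $x$ above it.

\subsection{Pure phases}
We use four standard facts.

\begin{itemize}
\item[(P1)] \emph{Comparison.} Run two dynamics $X,Y$ with the same updates, and let $V$ lie in both domains. Suppose each site of $\partial V$ is frozen to plus for $X$ or frozen to minus for $Y$. If $X_0\ge Y_0$ on $V$, this persists for all time. In particular, the two Gibbs measures are ordered on $V$.

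\item[(P2)] \emph{Exponential tails.} In the FK representation, whatever the states of the edges outside $B_k(x)$, a dual-open path joins a face at $x$ to the boundary of $B_k(x)$ with probability at most $Ce^{-ck}$ \cite[Proposition A.1]{CIV08}. Consequently, under any $\pi_U^+$, the minus cluster of a given site has diameter at least $k$ with probability at most $Ce^{-ck}$.

\item[(P3)] \emph{Screening.} If $U\triangle U'\subset Z$, one can couple $\sigma\sim\pi_U^+$, $\sigma'\sim\pi^+_{U'}$ and $\zeta\sim\pi^+_{U\cup U'}$ so that $\zeta\le\sigma,\sigma'$, and $\sigma=\sigma'$ off the minus clusters of $\zeta$ that meet $Z$. Likewise, if $\tau\le\tau'$ differ only on $Z$, samples of $\pi_U^\tau$ and $\pi_U^{\tau'}$ can be made to agree off the minus clusters of the first that meet $Z$. To see this, reveal those clusters site by site in the monotone coupling. They end up surrounded by sites that are plus in every sample.

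\item[(P4)] \emph{Thin sets.} If $U$ lies in two slabs of vertical thickness $r$ and slope in $[-2,0]$, then $\gap^{-1}\le C|U|e^{Cr}$ for every boundary condition. This is the cut-width bound; see \cite{Mar} and \cite[Lemma 4.2]{GG}.
\end{itemize}

\subsection{Random line representation}
Encode a configuration by the dual edges separating unequal spins. At each dual vertex, pair the south edge with the east edge and the north edge with the west edge. Splitting vertices of degree three or four along these pairs decomposes a set of dual edges into contours. A path $\gamma$ is \emph{admissible} if it forms a single contour, and $Q_\gamma$ consists of its edges and their partners. For a finite dual graph $\mathbb G$, let $Z_0(\mathbb G)$ be the sum of $e^{-2\beta|F|}$ over its even subgraphs $F$, and put
\[
q_{\mathbb G}(\gamma)=e^{-2\beta|\gamma|}\,Z_0(\mathbb G\setminus Q_\gamma)/Z_0(\mathbb G),\qquad q_\infty=\lim_{\mathbb G\uparrow(\Z^2)^*}q_{\mathbb G}.
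\]
Let $\xi$ be the surface tension and let $\tanh\beta^*=e^{-2\beta}$. The following hold for every $\mathbb G$, including the whole dual lattice.

\begin{itemize}
\item[(Q1)] The sum $\sum_{\gamma:a\to b}q_{\mathbb G}(\gamma)$ equals the two-point function $\langle\sigma_a\sigma_b\rangle_{\mathbb G,\beta^*}$ and is at most $e^{-\xi(b-a)}$. Paths through $z$ contribute at most $e^{-\xi(z-a)-\xi(b-z)}$ \cite[Section 6]{PV}. On the whole lattice the sum is at least $c|b-a|^{-1/2}e^{-\xi(b-a)}$ \cite[Theorem A]{CIV03}.

\item[(Q2)] $\xi$ is a norm, is smooth away from $0$, and satisfies $\xi(x)+\xi(y)-\xi(x+y)\ge c(|x|+|y|-|x+y|)$ \cite{PV,CIV03}.

\item[(Q3)] For finite $\mathbb G$ and edge sets $A,B$ \cite[Lemma A.1]{GG},
\[
0\le\log\frac{Z_0(\mathbb G\setminus(A\cup B))\,Z_0(\mathbb G)}{Z_0(\mathbb G\setminus A)\,Z_0(\mathbb G\setminus B)}\le C\sum_{e\in A,\,f\in B}e^{-c\,d(e,f)} .
\]
\end{itemize}

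Let $E_t(a,b)=\{z:|z-a|+|b-z|\le|b-a|+t\}$. Summing (Q1) over $z\notin E_t(a,b)$ and using (Q2) gives
\begin{equation}\label{eq:ellipse}
\sum_{\gamma:a\to b,\ \gamma\not\subset E_t(a,b)}q_{\mathbb G}(\gamma)\le C|b-a|^2e^{-\xi(b-a)-ct}.
\end{equation}
Suppose the chord $ab$ has slope in $[-2,0]$ and $t\ge1$. Then $E_t(a,b)$ extends at most $Ct$ beyond the columns of $a$ and $b$. Moreover, a point of $E_t(a,b)$ at horizontal distance $d$ from the nearer endpoint lies within
\begin{equation}\label{eq:width}
C\sqrt{t(d+t)}
\end{equation}
of the line $ab$.

\subsection{Dobrushin boxes}
Fix a line of slope in $[-2,0]$ and an interval $I$ of columns. A \emph{Dobrushin box} is a set
\[
R=\{x\in\Z^2:\ x_1\in I,\ -h_-<\hgt(x)\le h_+\},
\]
with boundary spins plus where $\hgt>0$ and minus elsewhere. Let $R^*$ consist of the duals of the edges meeting $R$, and write $q_R=q_{R^*}$. The interface $\Gamma$ joins dual vertices $a,b$ of height $O(1)$ on the two vertical sides. Its law is $q_R/\mathcal Z_R$, where $\mathcal Z_R=\langle\sigma_a\sigma_b\rangle_{R^*,\beta^*}$.

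Let $\chi_\gamma$ be the configuration whose only contour in $R^*$ is $\gamma$, and let $\col(\gamma)$ be the set of endpoints of the edges dual to $Q_\gamma$. Then $\Gamma=\gamma$ exactly when $\sigma=\chi_\gamma$ on $\col(\gamma)$. Therefore
\begin{equation}\label{eq:given}
\text{given }\Gamma=\gamma,\quad\text{the product }\sigma\chi_\gamma\text{ has law }\pi^+_{R\setminus\col(\gamma)} .
\end{equation}
The interface can also be traced edge by edge from either end. The spins inspected are determined by the portion traced, and they include both sides of each of its edges.

For a finite edge set $Q$, define
\[
\psi(Q)=\frac{Z_0(R^*\setminus Q)}{Z_0(R^*)}\ \lim_{\mathbb G\uparrow(\Z^2)^*}\frac{Z_0(\mathbb G)}{Z_0(\mathbb G\setminus Q)},
\]
so that $q_R(\gamma)=\psi(Q_\gamma)q_\infty(\gamma)$ and $\psi(\emptyset)=1$. For $Q'\subset Q$, applying (Q3) in $\mathbb G\setminus Q'$ gives
\begin{equation}\label{eq:psi}
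0\le\log\frac{\psi(Q)}{\psi(Q')}\le C\sum_{e\in Q\setminus Q'}e^{-c\,d(e,(R^*)^c)} .
\end{equation}
In particular $q_R\ge q_\infty$.

\begin{lemma}\label{lem:box}
There is $C$ such that, if $R$ has a large number $\ell$ of columns and $h_\pm\ge C\sqrt{\ell\log\ell}$, then
\[
\mathcal Z_R\ge\ell^{-C}e^{-\xi(b-a)}\qquad\text{and}\qquad \pi\big(\Gamma\not\subset E_t(a,b)\big)\le\ell^Ce^{-ct}.
\]
\end{lemma}

\begin{proof}
Take $t=C'\log\ell$ with $C'$ large. Choose $a',b'$ next to the chord, at distance $O(\log\ell)$ from $a,b$, such that $E_t(a',b')$ lies inside $R^*$. By (Q1), \eqref{eq:ellipse} and $q_R\ge q_\infty$, we have $\langle\sigma_{a'}\sigma_{b'}\rangle_{R^*,\beta^*}\ge\ell^{-1}e^{-\xi(b'-a')}$. By the GKS inequality, moving the endpoints back to $a,b$ costs a factor $(\tanh\beta^*)^{O(\log\ell)}$. This proves the first bound, and the second follows from \eqref{eq:ellipse}.
\end{proof}

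\subsection{Renewal representation of the interface}
Let $\cC=\{(x_1,x_2):x_1\ge0,\ -2x_1\le x_2\le0\}$. A vertex $v$ of a path is a \emph{cone-point} if the path lies in $v-\cC$ before $v$ and in $v+\cC$ after $v$. A path from $u$ to $v$ is \emph{forward-confined} if it lies in $u+\cC$, \emph{backward-confined} if it lies in $v-\cC$, and \emph{diamond-confined} if both hold. Diamond-confined paths begin and end with an east step and can be concatenated freely. For such paths, (Q3) gives $q_\infty(\gamma\circ\gamma')\ge q_\infty(\gamma)q_\infty(\gamma')$.

We quote the following from \cite[Propositions 3.8 and 3.10, Lemma 5.10]{GG}, which adapt \cite[Theorem 5.9]{IOSV}. We state it in the whole plane, where it is proved in \cite[Appendix A.3]{GG} before being restricted to a square.

\begin{proposition}\label{prop:OZ}
Let $a,b$ be distant dual vertices with $b_1>a_1$, whose chord has slope $s\in[-7/4,-1/4]$. Each admissible $\gamma:a\to b$ carries a random decoration $\mathfrak n$, with law $\mathcal P_\gamma$. The decoration selects some of the cone-points and cuts $(\gamma,\mathfrak n)$ there into decorated components. Put $\mathsf q(\gamma,\mathfrak n)=e^{\xi(b-a)}q_\infty(\gamma)\mathcal P_\gamma(\mathfrak n)$. The following hold with constants uniform in $s$.
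\begin{itemize}
\item[(i)] Decorated paths with fewer than three components have total weight at most $Ce^{-c|b-a|}$.
\item[(ii)] The others correspond bijectively to the sequences $\omega=(\omega_0,\dots,\omega_{N+1})$ of components with total displacement $b-a$, and
\[
\mathsf q(\omega)=\rho^L(\omega_0)\,\mathsf p(\omega_1)\cdots\mathsf p(\omega_N)\,\rho^R(\omega_{N+1}).
\]
Here $\rho^L$, $\mathsf p$ and $\rho^R$ are measures on backward-, diamond- and forward-confined decorated paths respectively.
\item[(iii)] $\mathsf p$ is a probability measure whose mean displacement has slope $s$. Under each of $\rho^L,\mathsf p,\rho^R$, the integral of $e^{c\cdot\mathrm{length}}$ is at most $C$.
\item[(iv)] Diamond-confined paths from $a$ to $b$ have total $q_\infty$-weight at least $c|b-a|^{-1/2}e^{-\xi(b-a)}$.
\end{itemize}
\end{proposition}

\section{Relaxation in slit domains and pure phases}\label{sec:local}

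This section proves two estimates. The first is a subexponential bound for domains of arbitrary shape, provided that the boundary condition changes sign only near a line.

\begin{lemma}\label{lem:slit}
Let $D$ lie in a box of radius $k\ge2$, let $\chi\in\{-1,+1\}^{\Z^2}$, and measure heights from a line of slope in $[-2,0]$. Suppose that $|\hgt(x)|\le10$ whenever $x\in D$ has a neighbour $y$ with $\chi_y\ne\chi_x$. Then the inverse gap of the dynamics for $\pi_D^\chi$ is at most
\[
\mathsf T(k):=\exp\big(C\sqrt{k\log k}\big).
\]
\end{lemma}

Note that $\mathsf T(Cw)=n^{o(1)}$. The second estimate concerns the plus phase. Let $\cG$ be the event that every minus cluster has diameter less than $w$.

\begin{lemma}\label{lem:pure}
Let $U$ lie in a box of radius $10n$, and let $\pi=\pi_U^+$. The following hold uniformly in $U$.
\begin{itemize}
\item[(a)] $\pi(\cG)\Var_\pi(g\mid\cG)\le n^{o(1)}\cE(g)$ for all $g$. Consequently $\Var_\pi(g)\le n^{o(1)}\cE(g)+\epsilon_n\|g\|_\infty^2$ with $\epsilon_n$ negligible.
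\item[(b)] The chain started from all plus and a stationary chain with the same updates agree at time $t_0$, except with negligible probability.
\end{itemize}
\end{lemma}

Both rely on the following observation.

\begin{lemma}\label{lem:proj}
Let $P_1,\dots,P_m$ be conditional expectations under a measure $\mu$. Suppose that from every starting point the kernel $P=P_1\cdots P_m$ is within total variation $1/16$ of $\mu$. Then $\Var_\mu(g)\le4m\sum_j\|g-P_jg\|_2^2$.
\end{lemma}

\begin{proof}
The operator $P-\mu$ has norm at most $1/8$ on $L^\infty$ and at most $2$ on $L^1$, hence at most $1/2$ on $L^2$. So $\|g-\mu[g]\|_2\le2\|g-Pg\|_2$. By telescoping, $\|g-Pg\|_2\le\sum_j\|g-P_jg\|_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:slit}]
We may assume that $k$ is large and that all heights in $D$ are $O(k)$. Let $r=C'\sqrt{k\log k}$ with $C'$ large. Put $V_0=D$ and $V_j=\{x\in D:|\hgt(x)|>jr\}$ for $j\ge1$. We claim that, for $j\ge1$ and any $\zeta$ equal to $\chi$ off $D$,
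\begin{equation}\label{eq:sweep}
\text{the marginals of $\pi_{V_j}^\zeta$ and $\pi_{V_j}^\chi$ on $V_{j+3}$ are within total variation $k^{-5}$.}
\end{equation}

By hypothesis, $\chi$ is constant on each component of $V_j$ together with its boundary, and different components are independent. By symmetry it suffices to treat the union $V$ of the components that lie above the line and have $\chi=+1$. On $\partial V$, the configuration $\zeta$ is plus except at sites of height at most $jr$. By (P3), we need only bound the $\pi_V^\zeta$-probability that a minus path in $V$ joins height $jr+2$ to height $(j+3)r$.

By (P1), this probability only increases if we pass to a Dobrushin box containing $V$, with $O(k)$ columns, whose bottom is at height $jr$ and whose line is at height $(j+1)r$. There the interface stays below height $(j+2)r$ with probability $1-k^{-6}$, by Lemma~\ref{lem:box} and \eqref{eq:width}. Given such an interface, \eqref{eq:given} and (P2) exclude the minus path with probability $1-k^{-6}$. This proves \eqref{eq:sweep}.

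Let $\mu=\pi_{V_1}^\chi$. On $V_j$, both $\mu$ and $\pi_D^\chi$ are mixtures of measures $\pi_{V_j}^\zeta$. Hence each $\pi^\zeta_{V_j}$ is within $2k^{-5}$ of $\mu$ on $V_{j+3}$, and $\pi_D^\chi$ is within $2k^{-5}$ of $\mu$ on $V_4$.

Take $m=O(k)$ with $V_{m+4}=\emptyset$. Starting from any $\zeta$, resample the blocks $W_j=V_j\setminus V_{j+4}$ in the order $j=m,\dots,0$. Suppose that before $W_j$ is resampled, with $j\ge1$, the law on $V_{j+4}$ is within $\delta$ of $\mu$. The spins off $V_j$ still equal $\zeta$. So after the resampling the law on $V_j$ is within $\delta+2k^{-5}$ of $\pi_{V_j}^\zeta$, and the law on $V_{j+3}$ is within $\delta+4k^{-5}$ of $\mu$. By induction, after $W_0$ is resampled the law is within $O(k^{-4})$ of $\pi_D^\chi$.

Now apply Lemma~\ref{lem:proj}, and then (P4) in each $W_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pure}]
(a) For $A\subset U$ let $\mu_A=\pi_A^+(\cdot\mid\cG)$. By (P2), $\mu_A$ is negligibly close to $\pi_A^+$. For $Z\subset\Z^2$, let $\mathcal H_Z$ record the spins of $Z$ and the minus clusters meeting $Z$. Given $\mathcal H_Z$, the undetermined spins have law $\mu_D$, where $D\subset A\setminus Z$ contains every site of $A$ at distance more than $w$ from $Z$.

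Let $Z'$ be at distance at least $4w$ from $Z$. On $\cG$, the record $\mathcal H_{Z'}$ depends only on the spins within distance $w$ of $Z'$. By (P2) and (P3), the law of those spins varies negligibly with $D$. So Lemma~\ref{lem:proj} gives
\[
\Var_{\mu_A}(g)\le8\,\mu_A\big[\Var(g\mid\mathcal H_Z)+\Var(g\mid\mathcal H_{Z'})\big].
\]
Apply this to $\mu_U$, with $Z$ and $Z'$ the columns with indices in $8w\Z$ and in $4w+8w\Z$. Then apply it to each resulting $\mu_D$, with rows in place of columns. Every final domain $D$ has its components in boxes of radius $4w$. By Lemma~\ref{lem:slit} and tensorization,
\[
\pi_D^+(\cG)\Var_{\mu_D}(g)\le\Var_{\pi_D^+}(g)\le\mathsf T(4w)\sum_{x\in D}\pi_D^+[\Var_x(g)].
\]
An outcome $o$ of the two revealments, leaving the domain $D$, satisfies $\pi(\cG)\mu_U(o)=\pi(o)\pi_D^+(\cG)$. Summing over outcomes proves the first claim. The second follows by centering $g$ at $\pi[g\mid\cG]$.

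(b) Fix $x\in U$ and let $U'=U\cap B_w(x)$. By (P1), the chain started from all plus lies below the corresponding chain for $\pi_{U'}^+$. At time $t_0$ the latter is within $e^{Cw^2-t_0/\mathsf T(w)}$ of equilibrium. By (P2) and (P3), $\pi^+_{U'}[\sigma_x]-\pi_U^+[\sigma_x]$ is negligible. Sum over $x$ in the monotone coupling.
\end{proof}

\section{Descent of Ornstein--Zernike interfaces}\label{sec:interface}

In this section $n^{1/2}\le\ell\le n$ and $H=\sqrt{\ell\log n}$. Heights are measured from a line of slope in $[-3/2,-1/2]$, and $I$ is an interval of $\ell$ columns. Our goal is the following local Hardy inequality.

\begin{proposition}\label{prop:local}
There are constants $\kappa,M,C$ with the following property. Let
\[
U\subset\{x:\ x_1\in I,\ -MH<\hgt(x)\le10\kappa H\},
\]
and let $\tau$ be plus at every site of $\partial U$ of height greater than $-MH$. Let $A$ be the event that $\sigma|_U$ has a minus cluster of diameter at least $w$ meeting $\{\hgt\ge5\kappa H\}$. Then, for all $g$,
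\[
\pi_U^\tau[g^2\one_A]\le\frac{C\ell^2}{\log n}\,\cE(g)+2n^{-18}\,\pi_U^\tau[g^2].
\]
\end{proposition}

We compare $U$ with the Dobrushin box $R$ on the $3\ell$ columns concentric with $I$, with $h_\pm=MH$. For the rest of the section, $\pi$ is the Gibbs measure of $R$. Call a configuration \emph{low} if $\Gamma\subset\{\hgt\le\kappa H\}$. The main work is the next lemma.

\begin{lemma}\label{lem:dirichlet}
There is $\kappa_0$, depending only on $\beta$, such that for all $\kappa\ge\kappa_0$, all $K$ and all sufficiently large $M$, there is $C$ for which the following holds. If $|g|\le1$ and $g$ vanishes on low configurations, then
\[
\pi[g^2]\le\frac{C\ell^2}{\log n}\,\cE(g)+n^{-K}.
\]
\end{lemma}

\subsection{Regular interfaces}
Decorate $\Gamma$ as in Proposition~\ref{prop:OZ}. The decorated interface $\omega$, with underlying path $\gamma$, has law
\begin{equation}\label{eq:hatpi}
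\widehat\pi(\omega)=\psi(Q_\gamma)\,\mathsf q(\omega)\big/\big(e^{\xi(b-a)}\mathcal Z_R\big).
\end{equation}
Note that $N\le3\ell$. An index $i$ is \emph{middle} if $w<i\le N-w$. Call $\omega$ \emph{inner} if $\gamma$ lies in $R^*\cap\{|\hgt|\le MH/2\}$, and \emph{safe} if $\gamma$ lies in $R^*\cap\{|\hgt|\le3MH/4\}$.

Define $\mathsf m(\omega)$ by \eqref{eq:hatpi}, with $Q_\gamma$ replaced by the edges reserved by the non-middle components. Then $\mathsf m$ is invariant under all permutations of the middle components. The middle components of a safe path are at distance at least $cw$ from $(R^*)^c$. So \eqref{eq:psi} gives
\begin{equation}\label{eq:exch}
\mathsf m(\omega)\le\widehat\pi(\omega)\le2\mathsf m(\omega)\qquad\text{for safe }\omega .
\end{equation}

Let $|\omega_i|$ be the length of $\omega_i$, and let $d_i$ be its vertical displacement relative to the chord $ab$. Thus $|d_i|\le2|\omega_i|$, and $d_i$ has mean zero under $\mathsf p$. For a constant $r$, call $\omega_i$ \emph{small} if $|\omega_i|\le r$. Let $\mu_r$ be the $\mathsf p$-mean of $d_i$ given that $\omega_i$ is small. Put $\tilde d_i=\mu_r$ if $\omega_i$ is small, and $\tilde d_i=d_i$ otherwise. We say that $\omega$ is \emph{regular} if it has at least three components and
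\begin{equation}\label{eq:regular}
\sum_{i=0}^{N+1}\exp\big(|\omega_i|^{2/3}\big)\le C_0\ell,\qquad\qquad\Big|\sum_{w<i\le j}\tilde d_i\Big|\le H\quad\text{for every middle }j .
\end{equation}

\begin{lemma}\label{lem:regular}
There is $C_0$, depending only on $\beta$, such that for every $K$ and all sufficiently large $r$ and $M$, the decorated interface is inner and regular with $\widehat\pi$-probability at least $1-n^{-K-2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:box}, there is $K_1=K_1(K)$ such that $\Gamma\subset E_t(a,b)$ for $t=K_1\log n$, with probability at least $1-n^{-K-3}$. By \eqref{eq:width}, such a path is inner if $M$ is large. It also reserves only $O(t+d)$ edges at distance $d$ from the vertical sides, so $\log\psi(Q_\Gamma)\le Ct$ by \eqref{eq:psi}. Using the bound on $\mathcal Z_R$, we get $\widehat\pi\le n^{K_2}\mathsf q$ on these paths, where $K_2$ depends only on $K$ and $\beta$.

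It remains to bound the $\mathsf q$-weight of irregular sequences. By Proposition~\ref{prop:OZ}, we may sum over $N\le3\ell$ and drop the constraint on the total displacement, so that the components become independent. The variable $\exp(|\omega_i|^{2/3})$ has moments of all orders. By Rosenthal's inequality, for a suitable $C_0$ the first condition in \eqref{eq:regular} fails with negligible weight.

The $\tilde d_i$ are centered. Their exponential tails give $\mathsf p[e^{\lambda\tilde d_i}]\le e^{\epsilon\lambda^2}$ for $|\lambda|\le c$, where $\epsilon=\epsilon(r)\to0$ as $r\to\infty$. By Chernoff's bound, the second condition fails with weight at most $Cn^{2-1/(12\epsilon)}$. Take $r$ large.
\end{proof}

We record some consequences of the first condition in \eqref{eq:regular}. Every component has length $O(w)$, and $\sum_id_i^2\le C_1\ell$ with $C_1$ depending only on $\beta$. By Cauchy--Schwarz, $N\ge c\ell$. At most $C_0\ell e^{-r^{2/3}}$ components are not small. Hence, for large $r$, there are at least $c\ell$ small middle components.

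\subsection{The cost of an exchange}
For a function $g$ of the spins, let $\bar g(\omega)=\pi[g\mid\Gamma=\gamma]$. For middle indices $j,j+1$, let $\omega^j$ be obtained by exchanging $\omega_j$ and $\omega_{j+1}$, and put $\mathsf c_j(\omega)=\exp\big((|\omega_j|+|\omega_{j+1}|)^{2/3}\big)$.

\begin{lemma}\label{lem:swap}
Summing over the pairs $(\omega,j)$ for which $\omega$ and $\omega^j$ are both safe, we have
\[
\mathcal D(g):=\sum_{\omega,j}\widehat\pi(\omega)\,\frac{(\bar g(\omega^j)-\bar g(\omega))^2}{\mathsf c_j(\omega)}\le C\,\cE(g).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: cells.} Let $u,v$ be dual vertices that can occur as the endpoints of $\omega_j\circ\omega_{j+1}$. Then $v-u\in\cC$ and $v_1-u_1\ge2$. Fix a down-right path $\gamma_{uv}$ from $u$ to $v$ that begins and ends with an east step and stays within vertical distance $3$ of the segment $uv$. For $k\ge|u-v|$, explore a configuration $\sigma$ as follows.

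Trace $\Gamma$ from $a$ until it first visits $u$, and from $b$ until it first visits $v$. Abandon the exploration unless this produces paths $\alpha\subset u-\cC$ and $\alpha'\subset v+\cC$. Otherwise, let $\chi$ be the configuration whose only contour is $\alpha\circ\gamma_{uv}\circ\alpha'$. It agrees with all the spins inspected so far. Now reveal the spins outside $B_{3k}(u)$. Also reveal the components of $\{\sigma\ne\chi\}$ that meet the complement of $B_{3k}(u)$, together with their neighbours. Let $D$ be the set of unrevealed sites.

The configurations producing the same outcome are those equal to $\sigma$ off $D$. We call this set a \emph{cell}. Since $\sigma=\chi$ on $\partial D$, the conditional law in the cell is $\pi_D^\chi$. An edge that meets $D$ and along which $\chi$ changes sign must be crossed by $\gamma_{uv}$. So Lemma~\ref{lem:slit} applies, with the line $uv$.

Let $\Delta_{uvk}$ be $g$ minus its mean over the cell, with $\Delta_{uvk}=0$ if the exploration is abandoned. The cells are disjoint, so
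\begin{equation}\label{eq:cell}
\pi[\Delta_{uvk}^2]\le\mathsf T(3k)\,\cE_{R\cap B_{3k}(u)}(g).
\end{equation}

\emph{Step 2: coupling.} Fix $(\omega,j)$. Let $\gamma,\gamma'$ be the paths of $\omega,\omega^j$, let $u,v$ be the endpoints of $\omega_j\circ\omega_{j+1}$, and put $z=|\omega_j|+|\omega_{j+1}|$. The two paths have the same $\alpha$ and $\alpha'$, hence the same $\chi$. Outside $Z=B_{z+10}(u)$ we have $\chi_\gamma=\chi_{\gamma'}=\chi$, and $\col(\gamma)$ agrees with $\col(\gamma')$.

By \eqref{eq:given} and (P3), we can couple $\sigma\sim\pi(\cdot\mid\gamma)$ and $\sigma'\sim\pi(\cdot\mid\gamma')$ with a plus-boundary sample $\zeta$. In this coupling $\sigma\chi_\gamma$ and $\sigma'\chi_{\gamma'}$ lie above $\zeta$, and they agree off the minus clusters of $\zeta$ that meet $Z$.

Let $\mathbf k$ be the least $k\ge2z+20$ such that no minus cluster of $\zeta$ of diameter at least $k/2$ meets $B_{3k}(u)$. Then $\sigma=\sigma'$ outside $B_{\mathbf k}(u)$. Also, the components revealed by the exploration with parameters $(u,v,\mathbf k)$ do not reach $B_{2\mathbf k}(u)$. Hence $\sigma$ and $\sigma'$ lie in the same cell, and
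\[
g(\sigma)-g(\sigma')=\Delta_{uv\mathbf k}(\sigma)-\Delta_{uv\mathbf k}(\sigma').
\]
By (P2), $\mathbb P(\mathbf k>k)\le Ck^2e^{-ck}$ for $k\ge2z+20$. Therefore $\mathbb E[\exp(\mathbf k^{3/5})]\le C\mathsf c_j(\omega)$. Cauchy--Schwarz now gives
\[
\frac{(\bar g(\omega^j)-\bar g(\omega))^2}{\mathsf c_j(\omega)}\le C\sum_{k\ge|u-v|}e^{-k^{3/5}}\Big(\pi[\Delta_{uvk}^2\mid\gamma]+\pi[\Delta_{uvk}^2\mid\gamma']\Big).
\]

\emph{Step 3: summation.} By \eqref{eq:exch}, $\widehat\pi(\omega)\le2\widehat\pi(\omega^j)$. For fixed $\omega$, different $j$ give different pairs $(u,v)$. For fixed $k$, a site belongs to $B_{3k}(u)$ for only $O(k^4)$ pairs $(u,v)$ with $|u-v|\le k$. So by \eqref{eq:cell},
\[
\mathcal D(g)\le C\sum_{u,v}\sum_{k\ge|u-v|}e^{-k^{3/5}}\pi[\Delta_{uvk}^2]\le C\sum_kk^4e^{-k^{3/5}}\mathsf T(3k)\,\cE(g),
\]
and the series converges.
\end{proof}

\subsection{Shuffling the small components}

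\begin{proof}[Proof of Lemma~\ref{lem:dirichlet}]
Choose $r$ and $M$ as in Lemma~\ref{lem:regular}. Let $\tilde g=\bar g$ on inner sequences and $\tilde g=0$ on all others. We have $\pi[g^2]=\pi[\Var(g\mid\Gamma)]+\widehat\pi[\bar g^2]$. Bound the first term by \eqref{eq:given} and Lemma~\ref{lem:pure}(a), and the second by Lemma~\ref{lem:regular} and \eqref{eq:exch}. This gives
\begin{equation}\label{eq:reduce}
\pi[g^2]\le n^{o(1)}\cE(g)+2\sum_{\omega\text{ regular}}\mathsf m(\omega)\tilde g(\omega)^2+2n^{-K-2}.
\end{equation}

\emph{Step 1: random transpositions.} Let $\mathcal M$ be the set of middle indices carrying small components, and let $m=|\mathcal M|$. The \emph{orbit} of $\omega$ is obtained by permuting these components among the positions $\mathcal M$. Both regularity and $\mathsf m$ are constant on orbits. On a regular orbit, consider the generator
\[
\mathcal Kf(\omega)=\frac1m\sum_{i<i'\in\mathcal M}\big(f(\omega^{ii'})-f(\omega)\big),
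\]
where $\omega^{ii'}$ has the components at $i$ and $i'$ transposed. Let $\bar d$ be the average of $d_i$ over $\mathcal M$. For middle $j$, put
\[
\Sigma_j=\sum_{i\in\mathcal M,\ i\le j}(d_i-\bar d).
\]

We first relate $\Sigma_j$ to the height of the path. The non-middle components have total length $O(w^2)=o(H)$. So the height at the end of $\omega_j$ is
\[
\Sigma_j+\sum_{w<i\le j}\tilde d_i+\#\{i\in\mathcal M:i\le j\}\,(\bar d-\mu_r)+o(H).
\]
At $j=N-w$ this height is $o(H)$ and $\Sigma_j=0$. By \eqref{eq:regular}, it follows that $m|\bar d-\mu_r|\le H+o(H)$. Hence every point of the path has height at most $\max_j\Sigma_j+4H$. Since $\tilde g$ vanishes on low paths,
\begin{equation}\label{eq:support}
\tilde g(\omega)\ne0\quad\Longrightarrow\quad\max_j\Sigma_j\ge(\kappa-4)H .
\end{equation}

Transposing $i\le j<i'$ changes $\Sigma_j$ by $d_{i'}-d_i$. Summing over such pairs gives
\[
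\mathcal K\Sigma_j=-\Sigma_j,\qquad\qquad\frac1m\sum_{i<i'\in\mathcal M}(d_i-d_{i'})^2\le\sum_id_i^2\le C_1\ell .
\]
Let $\theta=H/\ell$, so that $\theta H=\theta^2\ell=\log n$ and $4r\theta\le1$. Since $e^x\le1+x+x^2$ for $|x|\le1$,
\[
\mathcal Ke^{\theta\Sigma_j}\le e^{\theta\Sigma_j}\big(-\theta\Sigma_j+C_1\log n\big).
\]
Put $W=\sum_je^{\theta\Sigma_j}$. The average of $\theta\Sigma_j$ under the weights $e^{\theta\Sigma_j}/W$ equals $\log W$ minus the entropy of these weights. It is therefore at least $\theta\max_j\Sigma_j-\log(3\ell)$. With $\kappa_0=C_1+7$, \eqref{eq:support} now gives $-\mathcal KW/W\ge\log n$ wherever $\tilde g\ne0$.

For any positive $W$, the sum of $\tilde g^2(-\mathcal KW/W)$ over an orbit is at most the Dirichlet form of $\tilde g$ for $\mathcal K$. This follows from the inequality $(x^2/p-y^2/q)(p-q)\le(x-y)^2$ for $p,q>0$. Since $m\ge c\ell$, we obtain
\begin{equation}\label{eq:meanfield}
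\log n\sum_{\omega\text{ regular}}\mathsf m(\omega)\tilde g(\omega)^2\le\frac C\ell\sum_{\omega\text{ regular}}\mathsf m(\omega)\sum_{i<i'\in\mathcal M}\big(\tilde g(\omega^{ii'})-\tilde g(\omega)\big)^2 .
\end{equation}

\emph{Step 2: adjacent exchanges.} To pass from $\omega$ to $\omega^{ii'}$, move $\omega_i$ up to position $i'$ by adjacent exchanges, and then move $\omega_{i'}$ down to position $i$. Only small components are moved, so heights change by $O(r)$. Thus, if either $\omega$ or $\omega^{ii'}$ is inner, every sequence along the way is safe. By \eqref{eq:exch} and Lemma~\ref{lem:regular}, the terms of \eqref{eq:meanfield} in which exactly one of the two is inner contribute at most $C\ell n^{-K-2}$.

Suppose both are inner. Each step exchanges a small component with another component, and no component is passed more than twice. By \eqref{eq:regular}, the costs $\mathsf c_j$ of the steps add up to at most $C\ell$. Cauchy--Schwarz gives
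\[
\big(\bar g(\omega^{ii'})-\bar g(\omega)\big)^2\le C\ell\sum_{\text{steps }\eta\to\eta^j}\frac{(\bar g(\eta^j)-\bar g(\eta))^2}{\mathsf c_j(\eta)} .
\]
Fix $i$, $i'$ and the number of the step. Then $\omega\mapsto\eta$ is a fixed permutation of the middle components, so it is injective and preserves $\mathsf m$. Also, each $j$ is used by at most two steps. There are $O(\ell^2)$ pairs $i<i'$, so the right side of \eqref{eq:meanfield} is at most $C\ell^2\mathcal D(g)+C\ell n^{-K-2}$. Lemma~\ref{lem:swap} and \eqref{eq:reduce} complete the proof.
\end{proof}

\subsection{Transferring to rough domains}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Fix $\kappa\ge\kappa_0$ large, depending only on $\beta$. The constant $M\ge30\kappa$ is chosen in Step 2. Let $X$ be the dynamics for $\pi_U^\tau$, with semigroup $P_t$. We show that, for some $T\le C\ell^2$,
\begin{equation}\label{eq:descent}
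P_T(\sigma,A)\le n^{-20}\qquad\text{for every }\sigma .
\end{equation}
Every site of $\partial U$ is either plus for $X$ or lies below the bottom of $R$. So (P1) compares $X$ with the dynamics on $R$, under either the Dobrushin or the minus boundary condition.

\emph{Step 1: a warm start.} Let $A_0$ be the event that $\chi_\Gamma=-1$ on $U$. Let $z$ be a dual vertex nearest to the point at height $24\kappa H$ above the middle of the chord. Consider diamond-confined paths from $a$ to $z$ and from $z$ to $b$ that stay within vertical distance $\kappa H$ of their own chords. By Proposition~\ref{prop:OZ}(iv), \eqref{eq:ellipse} and \eqref{eq:width}, their total $q_\infty$-weights are at least $n^{-1}e^{-\xi(z-a)}$ and $n^{-1}e^{-\xi(b-z)}$.

Their concatenations lie in $R^*$ and pass above $U$. By smoothness of $\xi$, we have $\xi(z-a)+\xi(b-z)-\xi(b-a)\le C\kappa^2\log n$. Since $q_R\ge q_\infty$ and $\mathcal Z_R\le e^{-\xi(b-a)}$,
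\[
\pi(A_0)\ge n^{-K_0},\qquad\text{where $K_0$ depends on $\kappa$ but not on $M$.}
\]

Let $\mu=\pi(\cdot\mid A_0)$, and let $Y$ be the Dobrushin dynamics on $R$ started from $\mu$. By \eqref{eq:given}, $\mu$ is dominated by $\pi_R^-$ on $U$. Also, $X$ lies above the minus-boundary dynamics on $R$ started from all minus. By Lemma~\ref{lem:pure}(b) with the spins flipped, that chain is negligibly close to $\pi_R^-$ at time $t_0$. So, except with negligible probability, we can arrange that $X_{t_0+t}\ge Y_t$ on $U$ for all $t\ge0$.

\emph{Step 2: $Y$ becomes low.} Apply Lemma~\ref{lem:dirichlet} with $K=K_0+60$, which fixes $M$. Let $\phi_t(\sigma)$ be the probability that the Dobrushin dynamics started from $\sigma$ has not been low by time $t$. This function vanishes on low configurations, and
\[
\frac d{dt}\pi[\phi_t^2]=-2\cE(\phi_t)\le-\frac{2\log n}{C\ell^2}\big(\pi[\phi_t^2]-n^{-K}\big).
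\]
Hence $\pi[\phi_{T_1}^2]\le2n^{-K}$ for $T_1=CK\ell^2$. It follows that $\mu[\phi_{T_1}]\le(2n^{K_0-K})^{1/2}\le n^{-25}$.

\emph{Step 3: $Y$ does not rise again.} Let $R'=R\cap\{\hgt>2\kappa H\}$, viewed as a Dobrushin box whose line is at height $3\kappa H$. Let $\pi'$ be its Gibbs measure. Let $A'$ be the event that $\sigma|_{R'}$ has a minus cluster of diameter at least $w$ meeting $\{\hgt\ge5\kappa H\}$. Since $\kappa$ is large, Lemma~\ref{lem:box}, \eqref{eq:given} and (P2) give $\pi'(A')\le n^{-25}$.

Let $X^+$ be the dynamics on $R$ with plus boundary conditions, started from all plus. For low $\sigma$, run the Dobrushin dynamics from $\sigma$ with the same updates as $X^+$. Let $p(\sigma)$ be the probability that the two differ somewhere on $R'$ at time $t_0$. We claim that $\pi[p\one_{\mathrm{low}}]$ is negligible.

Indeed, given a low $\Gamma$, \eqref{eq:given} lets us couple $\sigma$ above a sample $\zeta_0\sim\pi_R^+$ on $\{\hgt>\kappa H+5\}$. Let $\zeta_t$ be the stationary plus-boundary chain started from $\zeta_0$. Violations of the order spread only along sequences of clock rings at adjacent sites. As $H\ge n^{1/4}\gg t_0$, they reach $R'$ by time $t_0$ with negligible probability. Finally, $\zeta_{t_0}=X^+_{t_0}$ except with negligible probability, by Lemma~\ref{lem:pure}(b). This proves the claim.

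The set $\mathcal B$ of low $\sigma$ with $p(\sigma)>n^{-25}$ therefore has negligible $\pi$-measure. A stationary chain visits $\mathcal B$ by time $T_1$ with probability at most $(1+|R|T_1)\pi(\mathcal B)$. Since $\mu\le n^{K_0}\pi$, the chain $Y$ does so with negligible probability.

At the first time that $Y$ is low, start a stationary chain $Y'$ for $\pi'$, and a copy of $X^+$, with the same updates as $Y$. We always have $Y'\le X^+$. If $Y$ is not in $\mathcal B$ at that time, then a time $t_0$ later we have $Y\ge Y'$ on $R'$, with probability at least $1-n^{-25}$. By (P1), this order persists. By the strong Markov property and Step 2,
\[
\mathbb P(Y_{T_1+t_0}\in A')\le4n^{-25}.
\]
If $X\ge Y$ on $U$ and $X\in A$, then $Y\in A'$. This proves \eqref{eq:descent} with $T=T_1+2t_0$.

\emph{Step 4: the Hardy inequality.} Use the norm of $L^2(\pi_U^\tau)$. By Jensen's inequality, reversibility and \eqref{eq:descent},
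\[
\|\one_AP_Tf\|^2\le\pi_U^\tau[f^2P_T\one_A]\le n^{-20}\|f\|^2 .
\]
Write $g=g_1+g_2$, where $g_1$ is the spectral projection of $g$ onto the eigenvalues at most $(\log n)/T$ of minus the generator. Then $g_1=P_Tf$ for some $f$ with $\|f\|\le n\|g\|$. Moreover $\|g_2\|^2\le T\cE(g)/\log n$. Hence
\[
\|\one_Ag\|^2\le2n^{-18}\|g\|^2+2T\cE(g)/\log n .\qedhere
\]
\end{proof}

\section{Mixing with plus boundary conditions}\label{sec:upper}

We now add up the local inequalities to obtain \eqref{eq:hardy}. Let $\Lambda\subset\Lambda_n$ and $\pi=\pi^+_\Lambda$. Let $S=S(\sigma)$ be the union of the minus clusters of diameter at least $w$.

Suppose $S\ne\emptyset$. For $s\in[-3/2,-1/2]$, let $z(s)$ be the leftmost maximizer of $x_2-sx_1$ over $S$. Its column $z_1(s)$ is monotone in $s$. For an interval $J$ of columns, let $\mathsf k(J)$ be the length of the interval $\{s:z_1(s)\in J\}$. Thus $\mathsf k$ is a probability measure on the columns, and it records the curvature of the convex hull of $S$.

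Call a dyadic interval $J$ \emph{heavy} if $S\ne\emptyset$ and
\[
\mathsf k(J)\ge\delta(|J|),\qquad\text{where }\ \delta(\ell)=C_*\sqrt{(\log n)/\ell}\ \text{ and }\ C_*=8(M+6\kappa).
\]
Otherwise call it \emph{light}. Write $3J$ and $4J$ for the concentric dilates of $J$, and $\cE_{4J}$ for the Dirichlet form of the sites of $\Lambda$ in the columns $4J$.

\subsection{Hardy inequality in a strip}

\begin{lemma}\label{lem:strip}
For every dyadic $J$ with $n^{1/2}\le|J|\le n/4$, and every $g$,
\[
\pi[g^2\one_{J\text{ heavy}}]\le\frac{C|J|^2}{\log n}\,\cE_{4J}(g)+n^{-15}\pi[g^2].
\]
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop:local} with $\ell=4|J|$ and $H=\sqrt{\ell\log n}$. The point is to choose the slope using only spins that are then kept fixed.

\emph{Step 1: choosing the slope.} Reveal all spins outside the columns $4J$. In the configuration restricted to the complement of the columns $3J$, reveal also the minus clusters that meet the complement of $4J$, together with their neighbours outside $3J$. Let $U_0$ be the set of unrevealed sites of $\Lambda$. It contains all sites of $\Lambda$ in the columns $3J$.

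Let $\mathcal Y$ be the set of revealed minus sites adjacent to $U_0$. They lie in the two columns bordering $3J$. They are joined by minus paths to the complement of $4J$, so $\mathcal Y\subset S$.

For $x\in J$, consider the function $s\mapsto\max_{y\in\mathcal Y}\big(y_2-s(y_1-x)\big)$. The sites in the left column give an increasing function of $s$, and those in the right column give a decreasing one. The slope at which these two functions cross does not depend on $x$. So there is a slope $s\in[-3/2,-1/2]$, determined by $\mathcal Y$, that minimizes the maximum over this range for every $x\in J$ at once. If $\mathcal Y=\emptyset$, take $s=-1$.

\emph{Step 2: windows.} For $j\in\Z$, put $\hgt_j(x)=x_2-sx_1-j\kappa H$, and let $W_j$ be the slab $\{-MH<\hgt_j\le10\kappa H\}$. Call $j$ \emph{available} if $W_j$ meets $\Lambda$ and $\hgt_j\le-MH$ on $\mathcal Y$.

For an available $j$, reveal further the spins of $U_0\setminus W_j$. Reveal also the minus clusters of the configuration in $U_0\cap\{\hgt_j>-MH\}$ that meet $\{\hgt_j>10\kappa H\}$, together with their neighbours. The remaining set $U\subset U_0\cap W_j$ has plus boundary spins at all heights above $-MH$. So Proposition~\ref{prop:local} applies to the conditional law. Let $A_j$ be the event that it concerns.

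Given the outcome of Step 1, there are $O(n)$ available $j$, and each site lies in $O(1)$ of the slabs. Averaging over the revealed spins and summing over $j$, we obtain
\[
\pi\Big[g^2\sum_{j\text{ available}}\one_{A_j}\Big]\le\frac{C|J|^2}{\log n}\,\cE_{4J}(g)+n^{-15}\pi[g^2].
\]

\emph{Step 3: if $J$ is heavy, some $A_j$ occurs.} Choose slopes $s_-<s_*<s_+$, spaced by $\mathsf k(J)/4$, whose maximizers all lie in the columns $J$. Put $z=z(s_*)$. Let $y\in\mathcal Y$ be in the right column. Since $y\in S$, we have $y_2-s_-y_1\le z_2(s_-)-s_-z_1(s_-)$. Therefore
\[
y_2-s_*y_1\le z_2(s_-)-s_*z_1(s_-)-(s_*-s_-)\big(y_1-z_1(s_-)\big)\le z_2-s_*z_1-\tfrac14\mathsf k(J)|J| .
\]
The same bound holds in the left column, using $s_+$. Heaviness gives $\frac14\mathsf k(J)|J|\ge(M+6\kappa)H$. By the minimizing property of $s$, applied with $x=z_1$,
\begin{equation}\label{eq:bulge}
y_2-sy_1\le z_2-sz_1-(M+6\kappa)H\qquad\text{for all }y\in\mathcal Y .
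\end{equation}

Let $x$ maximize $x_2-sx_1$ over $S\cap U_0$, a set which contains $z$. Choose $j$ with $5\kappa H\le\hgt_j(x)<6\kappa H$. By \eqref{eq:bulge}, $j$ is available.

The minus cluster of $x$ within $B_w(x)$ has diameter at least $w$. It is too high to meet $\mathcal Y$, so it lies in $U_0$. It is not revealed in Step 2, since otherwise $S\cap U_0$ would contain a site with $\hgt_j>10\kappa H$. So it lies in $U$, and $A_j$ occurs.
\end{proof}

\subsection{Summing over scales}

\begin{proof}[Proof of \eqref{eq:hardy}]
Let $\ell_0$ be the least power of two that is at least $n^{1/2}$. Let $L$ be the least power of two with $(2n/L)\delta(L)\le1/2$, so that $L^{3/2}\asymp n\sqrt{\log n}$. Consider the dyadic intervals that meet $[1,n]$ and have length in $[\ell_0,L]$. Give $J$ the weight $a_J=1$ if $|J|=\ell_0$, and $a_J=(|J|/L)^{3/2}$ otherwise. We claim that
\begin{equation}\label{eq:potential}
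S\ne\emptyset\quad\Longrightarrow\quad\sum_{J\text{ heavy}}a_J\frac{\log n}{|J|^2}\ge\frac cn .
\end{equation}

This is clear if some interval of length $\ell_0$ is heavy, so suppose that none is. The light intervals of length $L$ have total $\mathsf k$-mass at most $1/2$. Every column of a heavy interval of length $L$ lies in a light interval whose parent is heavy. The light children of $J$ have total mass at most $2\sqrt2\,\delta(|J|)$. Hence $\sum_{J\text{ heavy}}\delta(|J|)\ge c$. Since
\[
a_J\frac{\log n}{|J|^2}=\frac{\sqrt{\log n}}{C_*L^{3/2}}\,\delta(|J|)\asymp\frac{\delta(|J|)}n ,
\]
the claim follows.

Multiply Lemma~\ref{lem:strip} by $a_J(\log n)/|J|^2$ and sum over $J$. For each column, the weights of the intervals $J$ for which $4J$ contains it have a bounded sum. So \eqref{eq:potential} gives
\[
\frac cn\,\pi[g^2\one_{S\ne\emptyset}]\le C\cE(g)+n^{-13}\pi[g^2].\qedhere
\]
\end{proof}

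\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:gap}]
Note that $\cG=\{S=\emptyset\}$. Subtract a constant from $g$ so that $\pi[g\mid\cG]=0$. By \eqref{eq:hardy} and Lemma~\ref{lem:pure}(a),
\[
\pi[g^2]=\pi[g^2\one_{S\ne\emptyset}]+\pi(\cG)\Var_\pi(g\mid\cG)\le Cn\,\cE(g)+n^{-10}\pi[g^2].
\]
Thus $\Var_\pi(g)\le\pi[g^2]\le2Cn\,\cE(g)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:mix}]
Let $\pi=\pi^+_{\Lambda_n}$, and let $X^\pm$ be the chains started from all plus and all minus. By the monotone coupling, the worst-case distance to $\pi$ at time $t$ is at most $\sum_x\mathbb E[X_t^+(x)-X_t^-(x)]$. For $t\ge t_0$, the difference $\mathbb E[X_t^+(x)]-\pi[\sigma_x]$ is negligible, by Lemma~\ref{lem:pure}(b).

By (P1) and the same lemma with the spins flipped, $X^-_{t_0}$ dominates a sample from $\pi^-_{\Lambda_n}$, up to a negligible error. Changing the $4n$ boundary spins shows that $\pi^-_{\Lambda_n}\le e^{Cn}\pi$. So the chain started from $\pi^-_{\Lambda_n}$ is within $e^{Cn-t\,\gap}$ of $\pi$ at time $t$. Therefore
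\begin{equation}\label{eq:mixgap}
\tmix\le t_0+Cn/\gap ,
\end{equation}
which is $O(n^2)$.
\end{proof}

\section{Lower bounds and the autocorrelation}\label{sec:lower}

The lower bounds use an observable that measures the area of the droplet but ignores fluctuations inside the two phases. Write $\nabla_xF$ for the change in $F$ when the spin at $x$ is flipped, and put $\Theta=\sum_x(\nabla_xF)^2$.

\begin{lemma}\label{lem:observable}
There are $\theta,C>0$ and, for each large $n$, an increasing function $F:\{-1,+1\}^{\Lambda_n}\to[-n^2,n^2]$ with $|\nabla_xF|\le C$, such that for every box $\Lambda\supset\Lambda_n$,
\[
\pi^-_{\Lambda_n}[F]\le-0.9n^2,\qquad\pi_\Lambda^+[F]\ge0.9n^2,\qquad\pi^+_\Lambda[e^{\theta\Theta}]\le2 .
\]
\end{lemma}

\begin{proof}
Let $L_0$ be a large multiple of $4$, and put $L_{k+1}=L_k^2$ and $\epsilon_k=2^{-k-4}$. Tile $\Z^2$ by nested blocks of side $L_k$, which we call blocks of level $k$. The \emph{inner children} of a block of level $k+1$ are its $(L_k-2)^2$ sub-blocks of level $k$ that do not touch its boundary.

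\emph{Step 1: the function.} For $B$ of level $0$, let $F_B=+1$ if the concentric square of side $L_0/2$ has a left-right crossing by plus spins, and $F_B=-1$ otherwise. For $B$ of level $k+1$, average $F_{B'}$ over the inner children $B'$, divide by $1-4\epsilon_k$, and truncate to $[-1,1]$; this defines $F_B$. The \emph{top} level is the largest $k$ with $L_k\le n^{1/2}$. Let $F=\sum_B|B|F_B$, summed over the top blocks contained in $\Lambda_n$. Then $F$ is increasing, and
\[
|\nabla_xF|\le2L_0^2\prod_k(1-4\epsilon_k)^{-1}(1-2/L_k)^{-2}\le C .
\]

\emph{Step 2: quiet blocks.} Couple the spins with their FK edge configuration. A block of level $0$ is \emph{quiet} if its concentric square is crossed by open edges in both directions. A block of level $k+1$ is quiet if two conditions hold: at most a fraction $\epsilon_k$ of its inner children fail to be quiet, and no dual-open path of diameter $L_k/4$ or more meets the square formed by the inner children. Quietness depends only on the edges inside the block.

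We claim that a quiet block $B$ of level $k$ meets an FK cluster of diameter at least $L_k/4$ whose spin is $F_B$. This is clear at level $0$. In a quiet block of level $k+1$, the clusters supplied by the quiet inner children all coincide, since otherwise a long dual-open path would separate two of them. This common cluster has diameter at least $L_{k+1}/4$. The average over the inner children is within $2\epsilon_k$ of its spin, which proves the claim.

Flipping one spin changes this average by at most $2(L_k-2)^{-2}\le2\epsilon_k$, and so leaves $F_B$ unchanged. Hence $\nabla_xF=0$ whenever $x$ lies in a quiet block of level between $1$ and the top.

Let $p_k$ be the largest conditional probability that a block of level $k$ is not quiet, given the edges not inside it. By (P2) and a binomial tail bound,
\[
p_0\le CL_0e^{-cL_0},\qquad p_{k+1}\le CL_{k+1}^2e^{-cL_k}+(ep_k/\epsilon_k)^{\epsilon_k(L_k-2)^2}.
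\]
For large $L_0$, induction gives $p_{k+1}\le e^{-\sqrt{L_k}}$.

So each top block is quiet with probability $1-o(1)$. By (P2), its large cluster is also connected to the boundary with probability $1-o(1)$. This gives the two bounds on the mean of $F$.

\emph{Step 3: the exponential moment.} For $B$ of level $k\ge1$, let $N(B)$ be the number of sites of $B$ that lie in no quiet block of levels $1,\dots,k$. Then $\Theta\le C\sum_{B\text{ top}}N(B)$.

Put $\theta_1=L_1^{-2}$ and $\theta_{k+1}=(1-\epsilon_k)\theta_k$, so that $\inf_k\theta_k>0$. Let $z_k$ be the largest conditional expectation of $e^{\theta_kN(B)}-1$, given the edges not inside $B$. Then $z_1\le2p_1\le L_1^{-2}$.

For $B$ of level $k+1$, the count $N(B)$ vanishes if $B$ is quiet, and otherwise it is the sum of $N(B')$ over the $L_k^2$ sub-blocks. By H\"older's inequality and successive conditioning,
\[
z_{k+1}\le p_{k+1}^{\epsilon_k}(1+z_k)^{L_k^2}.
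\]
By induction, $z_{k+1}\le\exp(1-\epsilon_k\sqrt{L_k})\le L_{k+1}^{-2}$. Top blocks have side at least $n^{1/4}$, so at the top level $z_k$ is negligible. Then $(1+z_k)^{n^2}\le2$, which proves the last bound.
\end{proof}

\begin{lemma}\label{lem:slow}
Let $\Lambda\supset\Lambda_n$ be a box and let $\pi=\pi_\Lambda^+$. Let $\nu_0\le e^{C'n}\pi$ be a law whose marginal on $\Lambda_n$ is $\pi^-_{\Lambda_n}$, and let $\nu_t$ be the law of the dynamics at time $t$. There is $c=c(\beta,C')>0$ such that $\nu_t[F]\le-0.8n^2$ for all $t\le cn^2$.
\end{lemma}

\begin{proof}
Let $f_t=d\nu_t/d\pi$. We have $\Ent(f_0)\le C'n$ and $\frac d{dt}\Ent(f_t)\le-4\cE(\sqrt{f_t})$. Hence $\Ent(f_t)\le C'n$ and $\int_0^\infty\cE(\sqrt{f_t})\,dt\le C'n$. The entropy inequality and Lemma~\ref{lem:observable} give
\[
\nu_t[\Theta]\le\theta^{-1}(C'n+\log2)\le Cn .
\]
The derivative of $\nu_t[F]$ is $-\cE(f_t,F)$, where $\cE(\cdot,\cdot)$ is the bilinear Dirichlet form. Factor each difference of $f_t$ as a difference times a sum of square roots. Cauchy--Schwarz then gives
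\[
\cE(f_t,F)^2\le2\,\cE(\sqrt{f_t})\,\nu_t[\Theta].
\]
Integrating, and using Cauchy--Schwarz in time, we get $|\nu_t[F]-\nu_0[F]|\le Cn\sqrt t$.
\end{proof}

\begin{proof}[Proof of the remaining bounds in Theorems~\ref{thm:mix} and~\ref{thm:gap}]
Apply Lemma~\ref{lem:slow} with $\Lambda=\Lambda_n$ and $\nu_0=\pi^-_{\Lambda_n}$. For $t\le cn^2$ we have $\pi[F]-\nu_t[F]\ge1.7n^2$, while $|F|\le n^2$. So the distance to equilibrium exceeds $1/4$, and $\tmix\ge cn^2$. Combining this with \eqref{eq:mixgap} gives $\gap\le C/n$. Bounded values of $n$ are absorbed into the constants.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:auto}]
Let $\mathsf A(t)$ be the covariance in the statement, and let $P_t$ be the infinite-volume semigroup. By reversibility, $\mathsf A(2t)=\Var_{\pi^+_{\Z^2}}(P_t\sigma_0)$, and $\mathsf A$ is nonincreasing.

The upper bound follows the deduction in~\cite{MT}. Let $f=(1+\sigma_0)/2$ and $\Lambda=B_n(0)$, and let $P_t^\Lambda$ be the semigroup for $\pi_\Lambda^+$. By (P1),
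\[
\pi^+_{\Z^2}[(P_tf)^2]\le\pi_\Lambda^+[(P_t^\Lambda f)^2]\le\pi_\Lambda^+[f]^2+e^{-2t\,\gap}.
\]
By (P2) and (P3), $\pi_\Lambda^+[f]\le\pi^+_{\Z^2}[f]+Ce^{-cn}$. So Theorem~\ref{thm:gap} gives $\mathsf A(2t)\le Ce^{-cn}+Ce^{-ct/n}$. Take $n=\lceil\sqrt t\,\rceil$.

For the lower bound, let $\Lambda$ be a large box around $\Lambda_n$ and let $\pi=\pi_\Lambda^+$. Let $\nu_0$ be $\pi$ conditioned on $\partial\Lambda_n$ being all minus. Then $\nu_0\le e^{Cn}\pi$, and $\nu_t$ is stochastically dominated by $\pi$ for all $t$. Take $t=cn^2$. By Lemma~\ref{lem:slow}, the bound $|\nabla_xF|\le C$ and the monotone coupling,
\[
1.7n^2\le\pi[F]-\nu_t[F]\le C\sum_{x\in\Lambda_n}\big(\pi[\sigma_x]-\nu_t[\sigma_x]\big).
\]
So some $x\in\Lambda_n$ has $\pi[\sigma_x]-\nu_0[P_t^\Lambda\sigma_x]\ge c$. By Cauchy--Schwarz, $\Var_\pi(P_t^\Lambda\sigma_x)\ge c^2e^{-Cn}$.

Let $\Lambda\uparrow\Z^2$. Finite speed of propagation and translation invariance give $\mathsf A(2cn^2)\ge c^2e^{-Cn}$ for all large $n$. Since $\mathsf A$ is nonincreasing, the lower bound follows.
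\end{proof}

\end{document}
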